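\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\def\Q{\mathbf{Q}}\def\R{\mathbf{R}}\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}\def\T{\mathbf{T}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title{Heights, monomials and Mahler measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50 (11R06, 11C08, 42B05)}
\keywords{Height of a rational function, lacunary polynomial, Mahler measure,
Boyd's conjecture, Szeg\H{o}'s theorem, product formula}
\begin{document}

\begin{abstract}
We show that a rational function with algebraic coefficients and toric height
$H$ is a quotient of two Laurent polynomials with $\exp(H^{O(1)})$ terms. The
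bound is independent of the degree, of the number of variables and of the field
of coefficients, and it is optimal up to the exponent. We deduce Boyd's
closedness conjecture for the Mahler measures of irreducible integer
polynomials, reciprocal or not, that have bounded degree in one of their
variables. We also prove it for sequences of integer polynomials that are
bounded in $L^p$ for some $p>0$.
\end{abstract}
\maketitle

\section{Introduction}

The size of a rational function with algebraic coefficients can be measured by
its height, or by the number of monomials needed to write it down. We bound the
second quantity in terms of the first, and apply this bound to the limit points
of Mahler measures.

The height in question is a projective form of the logarithmic Mahler measure
$m(P)=\int_{\T^r}\log|P|$ of a Laurent polynomial $P$ in $r$ variables, where
the unit torus $\T^r$ carries its Haar probability measure. If $f=P/Q$, with $P$
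and $Q$ coprime in $\Z[z_1^{\pm1},\ldots,z_r^{\pm1}]$, it is given by
$$H(f)=\exp\int_{\T^r}\log\left(|P|^2+|Q|^2\right)^{1/2}.$$
For $r=0$ this is the Euclidean norm of a primitive vector of $\Z^2$. Over a
number field one takes a product over all places (see \S~\ref{heights}).

In contrast with the heights that Moriwaki~\cite{Mor} attaches to big
polarizations, this height has no Northcott property. A quotient of two
polynomials with few terms and small coefficients has small height whatever its
exponents are. Cancellation may also hide this shape: the polynomial
$1+z+\cdots+z^{n-1}=(1-z^n)/(1-z)$ has height at most $2$ for every $n$. Our
main result says that every function of small height is such a quotient.

\begin{theo}\label{main}
Let $k$ be a number field and $f\in k(z_1,\ldots,z_r)$ a non-zero rational
function of height $H$. Then $f=A/B$, where $A$ and $B$ are Laurent polynomials
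over $k$ with at most
$$(2H)^{32H^8}$$
terms each, whose exponents lie in a subgroup of $\Z^r$ of rank at most $2H^4$.
\end{theo}

The coefficients of $A$ and $B$ can be bounded as well
(Theorem~\ref{precise}). The statement is absolute: neither the degree nor the
discriminant of $k$ appears in it. An exponential bound for the number of terms
and a polynomial bound for the rank are both unavoidable.

\begin{theo}\label{sharp}
There are rational functions over $\Q$ of arbitrarily large height $H$ all of
whose denominators have at least $2^{H-1}$ terms. There are others for which the
rank in Theorem~\ref{main} cannot be less than $H^2-1$.
\end{theo}

Several earlier results are related to Theorem~\ref{main}. An integer polynomial
of bounded $L^1$ norm has boundedly many terms, by the solution of Littlewood's
conjecture due to Konyagin~\cite{Kon} and to McGehee, Pigno and
Smith~\cite{MPS}. The example above shows that this fails in $L^p$ for $p<1$,
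so that denominators have to be allowed. Cantor~\cite{Can}, extending work of
Salem~\cite{Sal}, proved that a power series with integer coefficients and
bounded characteristic in the unit disc is rational. Our theorem bounds the
complexity of the rational function, and as in their work the proof compares an
arithmetic lower bound and an analytic upper bound for a determinant. Fuchs,
Mantova and Zannier~\cite{FMZ} reach a conclusion of the same form as ours from
an algebraic hypothesis, namely that $f$ satisfies an equation of bounded degree
with few terms.

We come to Mahler measures. Let $\mathcal L$ be the set of the numbers $m(P)$,
where $P$ runs over the non-zero integer polynomials in any number of variables.
Boyd~\cite{Boyd} conjectured in 1981 that $\mathcal L$ is closed, and observed
that this would answer Lehmer's question. We prove the conjecture when the degree
in a single variable is bounded.

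\begin{theo}\label{degree}
Let $d\ge1$. The Mahler measures of the irreducible polynomials of
$\Z[z_1,\ldots,z_r,y]$, with $r$ arbitrary, whose degree in $y$ lies between
$1$ and $d$ form a closed subset of $\R$.
\end{theo}

This is a simplified form of Theorem~\ref{rows}, which also distributes these
polynomials into finitely many families when their measure is bounded.
Closedness was proved by Smyth~\cite{Sm18} for polynomials of bounded length, and
by Dobrowolski and Smyth~\cite{DS} for polynomials with a bounded number of
terms. Here the coefficients of the powers of $y$ are arbitrary. The case $d=2$
already includes the reciprocal polynomial that gives the smallest known limit
point $\log1.2554\ldots$ of Mahler measures (see~\cite{BM}).

The same method gives a result with no condition on the degree, which applies in
particular to reciprocal polynomials in one variable.

\begin{theo}\label{logplus}
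Let $(P_j)$ be a sequence of non-zero integer polynomials such that
$\int\log^+|P_j|$ is bounded. Then every limit point of the sequence $m(P_j)$
belongs to $\mathcal L$. If $m(P_j)$ tends to $0$, then $m(P_j)=0$ for all large
$j$.
\end{theo}

Since $\log^+x\le x^p/p$, the hypothesis holds as soon as $(P_j)$ is bounded in
$L^p$ for some $p>0$. We do not prove Boyd's conjecture in full, nor Lehmer's.
Remark~\ref{missing} states what the method would need in order to do so.

\section{Review of toric heights}

Let $k$ be a number field. For a place $v$ of $k$ we write $|\cdot|_v$ for the
absolute value that extends the usual one on $\Q_v$, and we put
$n_v=[k_v:\Q_v]/[k:\Q]$. Thus $\sum_{v\mid\infty}n_v=1$, and
$\prod_v|x|_v^{n_v}=1$ for $x\in k^\times$. When working at an archimedean place
$v$, we embed $k$ in $\C$ by an embedding that induces $v$.

\subsection{Laurent polynomials}
Let $r\ge0$. We abbreviate $k[z_1^{\pm1},\ldots,z_r^{\pm1}]$ to $k[z^{\pm1}]$,
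and we denote by $[z^a]P$ the coefficient of $z^a$ in $P$, for $a\in\Z^r$. The
group $\Z^r$ is ordered lexicographically. The \emph{order} of a non-zero Laurent
polynomial is its smallest exponent. We write $\mathcal U$ for the set of complex
Laurent polynomials of the form $1+\sum_{a>0}u_az^a$.

A tuple of Laurent polynomials is \emph{coprime} if its entries have no common
factor other than units. For integer polynomials this is understood in the
factorial ring $\Z[z^{\pm1}]$.

\subsection{Heights}\label{heights}
Let $P=(P_1,\ldots,P_n)$ be a non-zero tuple of elements of $k[z^{\pm1}]$. If
$v$ is finite, let $M_v(P)$ be the largest $v$-adic absolute value of a
coefficient of the $P_i$. If $v$ is archimedean, let
$$M_v(P)=\exp\int_{\T^r}\log\left(|P_1|^2+\cdots+|P_n|^2\right)^{1/2}.$$
The number $M(P)=\prod_vM_v(P)^{n_v}$ does not change when $k$ is enlarged.

Let $C$ be a single non-zero Laurent polynomial. By Gauss's lemma,
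$M(CP)=M(C)M(P)$. Moreover $M_v(C)$ is at least the absolute value of the lowest
coefficient of $C$; at an archimedean place this follows from Jensen's formula,
applied to each variable in turn. The product formula then gives $M(C)\ge1$.

\begin{defi}
The \emph{height} $H(x)$ of a point $x$ of $\mathbf P^{n-1}(k(z))$ is $M(P)$,
where $P$ is a coprime tuple representing $x$. The height of a rational function
$f$ is that of the point $(f:1)$.
\end{defi}

By the above, $H(x)\le M(P)$ for every tuple $P$ representing $x$. For a coprime
tuple of integer polynomials the finite places contribute $1$, and we recover the
formula of the introduction.

\subsection{A convexity inequality}
For constant polynomials the next statement is a case of the convexity lemma of
Gaudron and R\'emond~\cite[lemme~2.2]{GR}.

\begin{lemma}\label{convex}
If $P_1,\ldots,P_n$ are all non-zero, then $M(P_1,\ldots,P_n)\ge\sqrt n$.
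\end{lemma}

\begin{proof}
At a finite place, $M_v(P)\ge\prod_iM_v(P_i)^{1/n}$. At an archimedean place,
the inequality between the arithmetic and geometric means gives the same bound
with an extra factor $\sqrt n$. Hence
$M(P)\ge\sqrt n\prod_iM(P_i)^{1/n}\ge\sqrt n$.
\end{proof}

In particular, a non-zero rational function has height at least $\sqrt2$.

\section{Around Szeg\H{o}'s theorem}

Throughout this section $P$ and $Q$ are non-zero elements of $k[z^{\pm1}]$. We
put $M_v=M_v(P,Q)$ and $H=M(P,Q)$.

\subsection{The statement in several variables}
We use the following extension of Szeg\H{o}'s theorem, due to Helson and
Lowdenslager (see~\cite{HL} and~\cite[\S~8.3]{Rud}).

\begin{theo}\label{szego}
Let $W\ge0$ be a function on $\T^r$ such that $W$ and $\log W$ are integrable.
Then
$$\inf_{U\in\mathcal U}\int_{\T^r}|U|^2W=\exp\int_{\T^r}\log W.$$
\end{theo}

Take $W=|P|^2+|Q|^2$ at an archimedean place $v$. With Parseval's formula we
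obtain
\begin{equation}\label{inf}
M_v^2=\inf_{U\in\mathcal U}\ \sum_{a\in\Z^r}
\left(\bigl|[z^a]UP\bigr|^2+\bigl|[z^a]UQ\bigr|^2\right).
\end{equation}

\subsection{Initial minors}
A multiplier $U$ that nearly attains this infimum depends on $v$ and has no
arithmetic meaning. We therefore look for determinants that it leaves unchanged.

A space $V$ of Laurent polynomials, of finite dimension $n$, has a basis whose
elements have distinct orders $s_1<\cdots<s_n$ (Gaussian elimination). The set
$S(V)=\{s_1,\ldots,s_n\}$ is then the set of the orders of all non-zero elements
of $V$. It is invariant under extension of scalars.

\begin{lemma}\label{minor}
Let $Y_1,\ldots,Y_n$ be any basis of a subspace $V$ of $\C[z^{\pm1}]$. The
determinant $\det([z^{s_i}]Y_j)$ is non-zero, and it equals
$\det([z^{s_i}]UY_j)$ for every $U\in\mathcal U$.
\end{lemma}

\begin{proof}
A change of basis multiplies both determinants by the same non-zero factor, so we
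may assume that $Y_j$ has order $s_j$. Then $UY_j$ has the same order and the
same lowest coefficient as $Y_j$. The two matrices are therefore triangular, with
the same non-zero diagonal entries.
\end{proof}

\subsection{A measure on the exponents}
For a finite subset $\Phi$ of $\Z^r$, let $\mathcal Y(\Phi)$ be the family of the
$2|\Phi|$ polynomials $z^aP$ and $z^aQ$, $a\in\Phi$. A non-trivial linear
relation in this family is the same thing as an identity $P/Q=A/B$ in which all
the exponents of $A$ and $B$ lie in $\Phi$.

\begin{prop}\label{key}
Let $0<\delta<H^{-2}$. There is a probability measure $\mu$ on $\Z^r$ with the
following property. For every finite non-empty $\Phi\subset\Z^r$ such that
$\mathcal Y(\Phi)$ is linearly independent, there is a set $S\subset\Z^r$ with
$$|S|=2|\Phi|\qquad\text{and}\qquad\prod_{s\in S}\mu(s-\Phi)\ge\delta^{|S|}.$$
\end{prop}

\begin{proof}
For each archimedean place $v$ choose $U_v\in\mathcal U$ for which the sum
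in~\eqref{inf}, call it $c_v$, satisfies $c_v\le M_v^2/(\delta H^2)$. Define
probability measures on $\Z^r$ by
$$\mu_v(\{a\})=\frac{\bigl|[z^a]U_vP\bigr|^2+\bigl|[z^a]U_vQ\bigr|^2}{c_v}
\qquad\text{and}\qquad\mu=\sum_{v\mid\infty}n_v\mu_v.$$
They do not depend on $\Phi$.

Given $\Phi$, let $V$ be the span of $\mathcal Y(\Phi)$ and $S=S(V)$. Let
$\Delta\in k$ be the determinant of the matrix $([z^s]Y)$, with rows indexed by
$s\in S$ and columns by $Y\in\mathcal Y(\Phi)$. It is non-zero by
Lemma~\ref{minor}. At a finite place, the ultrametric inequality gives
$|\Delta|_v\le M_v^{|S|}$. At an archimedean place, the same lemma lets us
compute $\Delta$ from the matrix $([z^s]U_vY)$. The row $s$ of this matrix has
squared Euclidean norm
$$\sum_{a\in\Phi}\left(\bigl|[z^{s-a}]U_vP\bigr|^2+
\bigl|[z^{s-a}]U_vQ\bigr|^2\right)=c_v\,\mu_v(s-\Phi).$$
Hadamard's inequality therefore yields
$$|\Delta|_v^2\le\left(\frac{M_v^2}{\delta H^2}\right)^{|S|}
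\prod_{s\in S}\mu_v(s-\Phi).$$
Since $\prod_vM_v^{n_v}=H$ and $\sum_{v\mid\infty}n_v=1$, the product formula
gives
$$1\le\delta^{-|S|}\prod_{s\in S}\ \prod_{v\mid\infty}\mu_v(s-\Phi)^{n_v}.$$
By concavity of the logarithm, the inner product is at most $\mu(s-\Phi)$.
\end{proof}

The measures $\mu_v$ may be concentrated on unrelated sets, but $S$ is the same
at every place. This is why the field $k$ disappears from the estimates.

\subsection{The height of a minimal relation}
The same minors bound the coefficients of a relation, so that no Siegel lemma is
needed.

\begin{prop}\label{circuit}
Let $Y_1,\ldots,Y_n$ be a minimal linearly dependent subfamily of
$\mathcal Y(\Phi)$, and let $\sum_j\gamma_jY_j=0$ be a non-trivial relation. Then
$H(\gamma_1:\cdots:\gamma_n)\le H^{n-1}$.
\end{prop}

\begin{proof}
The $Y_j$ span a space $V$ of dimension $n-1$, and any $n-1$ of them form a
basis of $V$. By Lemma~\ref{minor}, the $(n-1)\times n$ matrix $([z^s]Y_j)$,
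$s\in S(V)$, has rank $n-1$. Its kernel contains
$\gamma=(\gamma_1,\ldots,\gamma_n)$, so after scaling the $\gamma_j$ are its
maximal minors, up to sign. Hence $\max_j|\gamma_j|_v\le M_v^{n-1}$ at a finite
place.

At an archimedean place, these minors are also those of $([z^s]UY_j)$, for any
$U\in\mathcal U$. The squared norm of each row of this matrix is at most the sum
in~\eqref{inf}. By the Cauchy--Binet formula and Hadamard's inequality,
$\sum_j|\gamma_j|_v^2$ is at most the $(n-1)$-th power of that sum. Taking the
infimum over $U$, we get $\sum_j|\gamma_j|_v^2\le M_v^{2(n-1)}$. It remains to
take the product over all places.
\end{proof}

\section{Heights and number of terms}

\subsection{Rational functions}
We prove the following more precise form of Theorem~\ref{main}.

\begin{theo}\label{precise}
Let $f\in k(z_1,\ldots,z_r)$ be non-zero, of height $H$. There are
$A,B\in k[z^{\pm1}]$ with $f=A/B$ such that:
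\begin{enumerate}
\item each of $A$ and $B$ has at most $(2H)^{32H^8}$ terms;
\item their exponents lie in a subgroup of $\Z^r$ of rank at most $2H^4$;
\item if they have $n$ terms in all, the point of $\mathbf P^{n-1}(k)$ formed by
their coefficients has height at most $H^{n-1}$.
\end{enumerate}
\end{theo}

The proof is an increment argument, of a kind familiar in additive combinatorics
(compare the quantitative idempotent theorem of Green and Sanders~\cite{GS}). We
apply Proposition~\ref{key} to a set $\Phi$ that is almost invariant under
translation by the exponents found so far. As $S$ is twice as large as $\Phi$, it
points to a part of $\mu$ that has not yet been seen. This can happen only a
bounded number of times.

\begin{proof}
Write $f=P/Q$ with $P$ and $Q$ coprime, so that $M(P,Q)=H\ge\sqrt2$. Put
$$\theta=\frac1{4H+1},\qquad\eta=\frac1{2H^4},\qquad
R=\lfloor(2H)^7\rfloor.$$
We have $H^{-4/(1-\theta)}=H^{-4}H^{-1/H}\ge e^{-1/e}H^{-4}>\eta$. We can
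therefore fix $\delta$ with $0<\delta<H^{-2}$ and
\begin{equation}\label{eta}\eta^{1-\theta}\le\delta^2.\end{equation}
Let $\mu$ be the measure given by Proposition~\ref{key}. Since
$\log(1+\theta)\ge1/(4H+2)\ge1/(6H)$ and $\log(2H)\le H$, we also have
\begin{equation}\label{R}
(R-1)\log(1+\theta)\ge\frac{128H^7-2}{6H}>14H^5\ge2H^4\log R.
\end{equation}

For $a_1,\ldots,a_j\in\Z^r$ and an integer $L\ge1$, write
$$\Pi_j(L)=\{\lambda_1a_1+\cdots+\lambda_ja_j\,;\ \lambda_i\in\Z,\
|\lambda_i|\le L\},$$
with $\Pi_0(L)=\{0\}$. We construct exponents $a_j$ and integers $L_j\ge1$ such
that the set $\Sigma_j=\Pi_j(L_j)$ satisfies $\mu(\Sigma_j)\ge j\eta$. We start
with $L_0=1$.

Suppose that stage $j$ has been reached. Then $j\le1/\eta=2H^4$. By~\eqref{R}
and Lemma~\ref{growth} of the appendix, there is an integer $q$ with $1\le q<R$
such that $\Phi=\Pi_j(qL_j)$ satisfies
\begin{equation}\label{folner}|\Phi+\Sigma_j|\le(1+\theta)|\Phi|.\end{equation}
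We take the least such $q$, which is $1$ when $j=0$. If $\mathcal Y(\Phi)$ is
linearly dependent, we stop.

Otherwise, let $S$ be the set given by Proposition~\ref{key}. By~\eqref{folner},
at least $(1-\theta)|\Phi|$ of its $2|\Phi|$ elements lie outside
$\Phi+\Sigma_j$. Suppose that $\mu(s-\Phi)<\eta$ for all of these elements. As
the other factors are at most $1$, inequality~\eqref{eta} gives
$$\prod_{s\in S}\mu(s-\Phi)<\eta^{(1-\theta)|\Phi|}\le\delta^{2|\Phi|},$$
which contradicts the proposition. So there is an $s\notin\Phi+\Sigma_j$ with
$\mu(s-\Phi)\ge\eta$. The first condition means that $s-\Phi$ is disjoint from
$\Sigma_j$. Put $a_{j+1}=s$ and $L_{j+1}=qL_j$. The set $\Sigma_{j+1}$ contains
both $\Sigma_j$ and $s-\Phi$, so $\mu(\Sigma_{j+1})\ge(j+1)\eta$, as required.

The construction must stop, at some stage $j\le2H^4$. The last set $\Phi$ lies
in the group generated by $a_1,\ldots,a_j$. By induction $qL_j\le R^j$, whence
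$$|\Phi|\le(3R^j)^j\le\left(3(2H)^{14H^4}\right)^{2H^4}\le(2H)^{32H^8}.$$
Choose a minimal linearly dependent subfamily of $\mathcal Y(\Phi)$. The
corresponding relation reads $BP-AQ=0$, where $A$ and $B$ have their exponents in
$\Phi$ and are not both zero. Since $PQ\ne0$, neither is zero, and $f=A/B$. This
proves (1) and (2), and (3) is Proposition~\ref{circuit}.
\end{proof}

\subsection{Points of projective space}
The \emph{length} of a tuple of integer polynomials is the sum of the absolute
values of all their coefficients.

\begin{coro}\label{tuple}
Let $x\in\mathbf P^{n-1}(k(z))$ have no zero coordinate and height at most $H$.
Then $n\le H^2$, and $x$ is represented by a tuple of Laurent polynomials with at
most $(2H)^{32H^{10}}$ terms each. If $k=\Q$, this tuple can be chosen with
integer coefficients and with length bounded in terms of $H$ alone.
\end{coro}

\begin{proof}
Let $(P_1,\ldots,P_n)$ be a coprime representative of $x$. Lemma~\ref{convex}
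gives $n\le H^2$. For $i\ge2$ we have $H(P_i/P_1)\le M(P_i,P_1)\le H$, and we
write $P_i/P_1=A_i/B_i$ as in Theorem~\ref{precise}. Multiply
$(1,A_2/B_2,\ldots,A_n/B_n)$ by $B_2\cdots B_n$. Each entry becomes a product of
$n-1$ polynomials with at most $N=(2H)^{32H^8}$ terms, which gives the stated
bound. If $k=\Q$, scale $(A_i,B_i)$ so that its coefficients are coprime
integers. By assertion (3) their absolute values are at most $H^{2N}$, and the
bound for the length follows.
\end{proof}

\subsection{Two examples}
\begin{proof}[Proof of Theorem~\ref{sharp}]
Consider first $f=\sum_{i=1}^r(1-z_i)^{-1}$. Its reduced denominator is
$Q=\prod_i(1-z_i)$, which is primitive and satisfies $m(Q)=0$. We have
$(1-e^{i\vartheta})^{-1}=(1+i\cot(\vartheta/2))/2$, and $\cot(\vartheta/2)$
follows the standard Cauchy law when $\vartheta$ is uniform. Hence $f$ is
distributed on $\T^r$ as $r(1+iX)/2$, where $X$ is a standard Cauchy variable.
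For $a,b>0$ the mean of $\log(a^2+b^2X^2)$ is $2\log(a+b)$, so
$$H(f)=\sqrt{1+r^2/4}+r/2\in[r,r+1].$$
Every denominator of $f$ is a non-zero multiple of $Q$, and such a multiple has
at least $2^r$ terms. Indeed, as a polynomial in $z_r$ it has at least two
non-zero coefficients, each divisible by $\prod_{i<r}(1-z_i)$, and one concludes
by induction on $r$.

Consider next $f=z_1+\cdots+z_r$. Jensen's inequality gives
$H(f)^2\le\int(1+|f|^2)=r+1$. If $f=A/B$ with exponents in a subgroup of rank
less than $r$, then $f$ is invariant under a subtorus of positive dimension,
which is false. The rank is thus $r\ge H(f)^2-1$. By Theorem~\ref{main}, these
heights are unbounded.
\end{proof}

\subsection{Polynomials over abelian fields}
Here is an application in which independence of the field matters. It uses the
quotient of a polynomial by its reciprocal, as in Smyth's
theorem~\cite{Sm71}. We write $h$ for the absolute logarithmic Weil height.

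\begin{coro}
Let $\alpha\in\C^\times$ be algebraic, of degree $D$ over the maximal abelian
extension $\Q^{\mathrm{ab}}$ of $\Q$. Suppose that $1/\overline\alpha$ is not
conjugate to $\alpha$ over $\Q^{\mathrm{ab}}$. Then $\alpha$ is a root of a
non-zero polynomial over $\Q^{\mathrm{ab}}$ with at most $(2H)^{32H^8}$ terms,
where $H=\sqrt2\,e^{2Dh(\alpha)}$.
\end{coro}

\begin{proof}
Let $P$ be the monic minimal polynomial of $\alpha$ over $\Q^{\mathrm{ab}}$, and
let $k$ be a cyclotomic field containing its coefficients. The polynomial
$Q(z)=z^D\overline P(1/z)$ is prime to $P$ by hypothesis, and
$M(P)=M(Q)=e^{Dh(\alpha)}$. At every place, $M_v(P)$ and $M_v(Q)$ are at
least $1$. At a finite place it follows that $M_v(P,Q)\le M_v(P)M_v(Q)$. Complex
conjugation commutes with the embeddings of $k$, so at each archimedean place
$|P|=|Q|$ on the unit circle, and $M_v(P,Q)=\sqrt2M_v(P)$. Thus $H(P/Q)\le H$. In
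the identity $P/Q=A/B$ given by Theorem~\ref{main}, $P$ divides $A$.
\end{proof}

\section{Heights and monomial substitutions}

From now on, polynomials have integer coefficients unless the contrary is stated.
For a homomorphism $\varphi\colon\Z^s\to\Z^r$ and a Laurent polynomial
$F=\sum_ac_ax^a$ in $s$ variables, we put $F^\varphi=\sum_ac_az^{\varphi(a)}$.
We denote by $\rho(\varphi)$ the least supremum norm of a non-zero element of the
kernel of $\varphi$, with $\rho(\varphi)=\infty$ if $\varphi$ is injective.

\subsection{Generic substitutions}
We need two known results on substitutions in one variable.

\begin{theo}[Lawton~\cite{Law}]\label{lawton}
Let $F\ne0$ be a Laurent polynomial in $s$ variables and let $\varepsilon>0$.
There is a real number $c$ such that $F^\varphi\ne0$ and
$|m(F^\varphi)-m(F)|\le\varepsilon$ for every $\varphi\colon\Z^s\to\Z$ with
$\rho(\varphi)>c$.
\end{theo}

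\begin{theo}[Bombieri and Zannier, see the appendix of~\cite{Sch}]\label{bz}
Let $F$ and $G$ be coprime in $\Q[x_1^{\pm1},\ldots,x_s^{\pm1}]$. There is a real
number $c$ such that, for every $\varphi\colon\Z^s\to\Z$ with $\rho(\varphi)>c$,
all common zeros of $F^\varphi$ and $G^\varphi$ in $\C^\times$ are roots of
unity.
\end{theo}

Both extend to substitutions in any number of variables; for the first, see
also~\cite{Sm18}.

\begin{lemma}\label{generic}
In the following assertions $r$ is arbitrary and $c$ does not depend on it.
\begin{enumerate}
\item Theorem~\ref{lawton} holds for homomorphisms $\varphi\colon\Z^s\to\Z^r$.
\item Let $(F_1,\ldots,F_n)$ be a coprime tuple of non-zero elements of
$\Z[x^{\pm1}]$. There is a real number $c$ such that, for every
$\varphi\colon\Z^s\to\Z^r$ with $\rho(\varphi)>c$, each common divisor $C$ of the
$F_i^\varphi$ in $\Z[z^{\pm1}]$ satisfies $m(C)=0$.
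\end{enumerate}
\end{lemma}

\begin{proof}
Define $\kappa_q\colon\Z^r\to\Z$ by $\kappa_q(a)=a_1+qa_2+\cdots+q^{r-1}a_r$, so
that $\rho(\kappa_q)\ge q$. If $\rho(\varphi)>c$, then $\rho(\kappa_q\varphi)>c$
for all large $q$, because only finitely many vectors have norm at most $c$.

(1) With the constant $c$ of Theorem~\ref{lawton}, we obtain $F^\varphi\ne0$ and
$|m(F^{\kappa_q\varphi})-m(F)|\le\varepsilon$ for large $q$. Let $q$ tend to
infinity and apply the same theorem to $F^\varphi$.

(2) Some integer linear combination $G$ of $F_2,\ldots,F_n$ is prime to $F_1$ in
$\Q[x^{\pm1}]$, since each irreducible factor of $F_1$ in this ring excludes only
a proper subspace of coefficients. Take $c$ as in Theorem~\ref{bz} for
$(F_1,G)$, and so large that $\rho(\varphi)>c$ forces $\varphi$ to be injective
on the set of exponents of each $F_i$. Then $F_i^\varphi$ has the same
coefficients as $F_i$, so $C$ is primitive. For large $q$, the polynomial
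$C^{\kappa_q}$ is primitive and divides both $F_1^{\kappa_q\varphi}$ and
$G^{\kappa_q\varphi}$. Up to a unit it is therefore a product of cyclotomic
polynomials, and $m(C^{\kappa_q})=0$. Theorem~\ref{lawton} gives $m(C)=0$.
\end{proof}

\subsection{A substitute for Northcott's theorem}
\begin{prop}\label{extract}
Let $(P_j)$ be a sequence of coprime tuples of non-zero integer Laurent
polynomials, in any numbers of variables, such that $M(P_j)$ is bounded. After
passing to a subsequence, there are a fixed coprime tuple $F$ of non-zero
elements of $\Z[x_1^{\pm1},\ldots,x_s^{\pm1}]$, homomorphisms $\varphi_j$ and
integer Laurent polynomials $C_j$ such that
$$C_jP_j=F^{\varphi_j},\qquad m(C_j)=0,\qquad\rho(\varphi_j)\to\infty.$$
\end{prop}

\begin{proof}
By Corollary~\ref{tuple}, each $P_j$ is proportional to an integer tuple $A_j$ of
bounded length. Along a subsequence, the number of entries of $A_j$ and the list
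of the non-zero coefficients of each entry are constant. Giving each term a
variable of its own, we obtain a tuple $F$ and homomorphisms $\varphi_j$ with
$F^{\varphi_j}=A_j$.

Now consider all choices of a subsequence, of an integer tuple $F$ in $s$
variables and of homomorphisms $\varphi_j$ such that $F^{\varphi_j}$ is non-zero
and proportional to $P_j$. Take one with $s$ minimal. Dividing $F$ by the
greatest common divisor of its entries, we may assume that it is coprime. Its
entries are non-zero, since those of $P_j$ are.

Suppose that $\rho(\varphi_j)$ does not tend to infinity. Then a fixed non-zero
$b\in\Z^s$ lies in infinitely many of the kernels. We may take $b$ primitive,
because the targets are torsion-free. These $\varphi_j$ factor through
$\Z^s/\Z b\simeq\Z^{s-1}$, which contradicts the minimality of $s$.

Finally, since $P_j$ is coprime, the factor $C_j$ defined by
$F^{\varphi_j}=C_jP_j$ is an integer Laurent polynomial. By
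Lemma~\ref{generic}(2), $m(C_j)=0$ for all large $j$.
\end{proof}

\section{Mahler measures}

\subsection{Numerators of bounded height}
For $H\ge\sqrt2$, let $\mathcal K_H$ be the set of the numbers $m(P)$, where
$(P,Q)$ runs over the coprime pairs of non-zero integer Laurent polynomials with
$M(P,Q)\le H$. It is contained in $\mathcal L\cap[0,\log H]$.

\begin{theo}\label{compact}
The set $\mathcal K_H$ is compact, and $0$ is an isolated point of it.
\end{theo}

\begin{proof}
Let $(P_j,Q_j)$ be a sequence of such pairs, and apply
Proposition~\ref{extract}, with $F=(F_1,F_2)$. Along the subsequence,
$m(P_j)=m(F_1^{\varphi_j})$, which tends to $m(F_1)$ by Lemma~\ref{generic}(1).
On the torus, $|F_1|^2+|F_2|^2$ coincides with the Laurent polynomial
$W=F_1(x)F_1(x^{-1})+F_2(x)F_2(x^{-1})$. Hence
$$2\log M(F)=m(W)=\lim m(W^{\varphi_j})=\lim2\log M(P_j,Q_j)\le2\log H.$$
So $m(F_1)\in\mathcal K_H$, which proves compactness.

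If $m(P_j)$ tends to $0$, then $m(F_1)=0$. By Kronecker's theorem in several
variables~\cite{BoydK}, $F_1$ is then a unit times a product of cyclotomic
polynomials evaluated at non-constant monomials. The same is true of
$F_1^{\varphi_j}$ once $\rho(\varphi_j)$ is large, so $m(P_j)=0$ for infinitely
many $j$. Thus no sequence of positive elements of $\mathcal K_H$ tends to $0$.
\end{proof}

Theorem~\ref{logplus} follows by taking $Q=1$, since
$\log M(P,1)\le\frac12\log2+\int\log^+|P|$.

\subsection{Polynomials with few rows}
Let $z$ and $y$ be two disjoint finite families of variables. A non-zero Laurent
polynomial in $(z,y)$ can be written
$$G=\sum_{i=1}^ng_i(z)\,y^{b_i},$$
with distinct exponents $b_i$ and non-zero $g_i$. We call $g_1,\ldots,g_n$ the
\emph{rows} of $G$.

\begin{lemma}\label{ds}
If $G$ has coefficients in a number field and has $n$ rows, then
$M(g_1,\ldots,g_n)\le3^nM(G)$.
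\end{lemma}

\begin{proof}
At a finite place the two local factors are equal. By a theorem of Dobrowolski
and Smyth~\cite{DS}, the coefficients of a non-zero complex Laurent polynomial $E$ with
at most $n$ terms, in any number of variables, have modulus at most
$2^{n-1}e^{m(E)}$. Their Euclidean norm is thus at most $3^ne^{m(E)}$. At an
archimedean place, apply this to $E=G(z,\cdot)$ for almost every $z$ in the unit
torus, take logarithms and integrate over $z$.
\end{proof}

Together with Corollary~\ref{tuple}, this shows that a polynomial over
$\overline\Q$ with $n$ coprime rows divides a non-zero polynomial whose number of
terms is bounded in terms of $n$ and $M(G)$ alone. Over $\Z$ we can say more. Let
$\mathcal P_\ell$ be the set of the integer Laurent polynomials, in any two
families of variables, that have at most $\ell$ rows and whose rows form a
coprime tuple. When the family $z$ is empty, these are the primitive polynomials
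with at most $\ell$ terms, which are treated in~\cite{DS}.

\begin{theo}\label{rows}
For every $\ell\ge1$, the set $\{m(G)\,;\ G\in\mathcal P_\ell\}$ is closed.
Moreover, for every $T$ there is a finite subset $\mathcal F$ of
$\mathcal P_\ell$ with the following property. Each $G\in\mathcal P_\ell$ with
$m(G)\le T$ satisfies $CG=E^\chi$ for some $E\in\mathcal F$, some homomorphism
$\chi$ and some integer Laurent polynomial $C$ with $m(C)=0$.
\end{theo}

\begin{proof}
Let $G_j=\sum_ig_{ij}y^{b_{ij}}$ be a sequence in $\mathcal P_\ell$ with
$m(G_j)\le T$. These polynomials are primitive, so $M(G_j)=e^{m(G_j)}$. By
Lemma~\ref{ds}, Proposition~\ref{extract} applies to their tuples of rows. Along
a subsequence we thus have $C_jg_{ij}=F_i^{\varphi_j}$ for $1\le i\le n$, where
$(F_1,\ldots,F_n)$ is coprime, $m(C_j)=0$ and $\rho(\varphi_j)\to\infty$.

Next choose a further subsequence, vectors $b_1,\ldots,b_n\in\Z^t$ and
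homomorphisms $\psi_j$ with $\psi_j(b_i)=b_{ij}$, in such a way that $t$ is
minimal. Such a choice exists, since $t=n$ is possible. As in the proof of
Proposition~\ref{extract}, minimality forces $\rho(\psi_j)\to\infty$. The $b_i$
are distinct, so the polynomial $E=\sum_iF_i(x)y^{b_i}$ belongs to
$\mathcal P_\ell$. With $\chi_j=\varphi_j\oplus\psi_j$, we have
\begin{equation}\label{limit}
C_jG_j=E^{\chi_j},\qquad m(C_j)=0,\qquad\rho(\chi_j)\to\infty.
\end{equation}
By Lemma~\ref{generic}(1), $m(G_j)$ tends to $m(E)$ along the subsequence. This
proves the first assertion.

For the second, enumerate $\mathcal P_\ell$ as $E_1,E_2,\ldots$ If no finite set
$\mathcal F$ were suitable, we could choose, for each $j$, a polynomial
$G_j\in\mathcal P_\ell$ with $m(G_j)\le T$ that is not obtained in the stated way
from any of $E_1,\ldots,E_j$. This contradicts~\eqref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degree}]
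Let $(G_j)$ be a sequence of polynomials as in the statement, whose measures tend
to a real number $\lambda$. Since $m(1+y)=0$, we may assume that $\lambda>0$ and
that $m(G_j)>0$ for all $j$. Then $G_j$ is a prime element of the ring of integer
Laurent polynomials, and it belongs to $\mathcal P_{d+1}$.

In the preceding proof the exponents $b_{ij}$ now lie in $\{0,\ldots,d\}$. We may
therefore assume that they do not depend on $j$, and take for $\psi_j$ the
identity of $\Z$. We obtain~\eqref{limit} with $E$ of degree at most $d$ in the
single variable $y$.

Write $E$ as a unit times a product of irreducible polynomials of $\Z[x,y]$ that
are not units of the Laurent ring. The rows of $E$ are coprime, so each of these
factors has degree between $1$ and $d$ in $y$. The prime element $G_j$ divides
the image under $\chi_j$ of one of the factors. Passing to a subsequence, we may
assume that this factor $E'$ does not depend on $j$. Then $(E')^{\chi_j}/G_j$
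divides $C_j$, so it has measure $0$. Hence $m(G_j)=m((E')^{\chi_j})$, and
Lemma~\ref{generic}(1) gives $\lambda=m(E')$.
\end{proof}

\begin{rema}\label{missing}
Suppose that for every $T$ there is an $H$ such that each irreducible integer
polynomial $P$ with $m(P)\le T$ is prime to some $Q\ne0$ with $M(P,Q)\le H$.
Then Theorem~\ref{compact} gives Lehmer's conjecture. It also shows that every
element of $\mathcal L\cap[0,T]$ is a sum of boundedly many elements of the
compact set $\mathcal K_H\subset\mathcal L$, so that $\mathcal L$ is closed. When
$P$ has few rows, and at least two, any one of them can serve as $Q$. When
$\int\log^+|P|$ is bounded, one can take $Q=1$. We do not know how to find such a
$Q$ in general.
\end{rema}

\section{Appendix: growth of progressions}

Let $a_1,\ldots,a_j$ be elements of an abelian group. For an integer $L\ge1$,
let $\Pi(L)$ be the set of the sums $\sum_i\lambda_ia_i$ with $\lambda_i\in\Z$
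and $|\lambda_i|\le L$. The $a_i$ are not assumed to be independent. The
following standard pigeonhole argument was used in the proof of
Theorem~\ref{precise}.

\begin{lemma}\label{growth}
Let $\theta>0$ and let $R\ge2$ be an integer such that $(1+\theta)^{R-1}>R^j$.
For every $L\ge1$ there is an integer $q$ with $1\le q<R$ such that
$$|\Pi(qL)+\Pi(L)|\le(1+\theta)\,|\Pi(qL)|.$$
\end{lemma}

\begin{proof}
We have $\Pi(qL)+\Pi(L)=\Pi((q+1)L)$. If the inequality failed for
$q=1,\ldots,R-1$, we would therefore get
$$|\Pi(RL)|>(1+\theta)^{R-1}|\Pi(L)|>R^j\,|\Pi(L)|.$$
But the integers of $[-RL,RL]$ are covered by $R$ integer translates of
$[-L,L]$. Hence $\Pi(RL)$ is covered by $R^j$ translates of $\Pi(L)$, a
contradiction.
\end{proof}

\end{document}
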